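\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\B}{\mathbb B}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\p}{\psi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\numberwithin{equation}{section}

\begin{document}

\title[Monge-Amp\`ere potentials on normal spaces]{The modulus of continuity of Monge-Amp\`ere potentials on normal K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that on every compact normal K\"ahler space, solutions to complex Monge-Amp\`ere equations with $L^p$ density have a logarithmic modulus of continuity. We also show that they need not be H\"older continuous. In every dimension $n\geq 3$ there are projective examples, with continuous density, whose modulus of continuity is almost logarithmic.
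\end{abstract}

\maketitle

\section*{Introduction}

On a compact K\"ahler manifold, the solution of $(\omega+dd^c\f)^n=f\omega^n$ is H\"older continuous whenever $f\in L^p$, $p>1$ \cite{Kol08}. On a normal K\"ahler space the solution is bounded \cite{EGZ09}, and locally H\"older continuous on the regular part \cite{DDGHKZ}. Its behaviour at singular points is the issue left open, for pull-backs of K\"ahler forms, by the erratum \cite{EGZ17} to \cite{EGZ11}.

Continuity was obtained for Hodge forms in \cite{EGZ09,DZ10,CGZ13}, at isolated singularities in \cite{GGZ23}, and in general by Cho and Choi \cite{CC25}. Moduli of continuity are known under additional hypotheses. Do and Vu \cite{DV} prove logarithmic ones in certain semi-ample classes. H\"older continuity holds for K\"ahler-Einstein potentials on smoothable varieties \cite{GKSS,GSS26}. The Dirichlet problem on Stein spaces is studied in \cite{CG,Che26}. As far as we know, no modulus was available for arbitrary normal singularities, and it was open whether H\"older continuity always holds (see \cite{DGZ16,GGZ23} for discussions).

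We answer both questions.

\begin{thmA}
Let $(X,\omega)$ be a compact normal K\"ahler space and let $\f$ be a bounded $\omega$-psh solution of $(\omega+dd^c\f)^n=f\omega^n$, with $f\in L^p(\omega^n)$, $p>1$. There are $C,\alpha>0$, depending only on $X,\omega,p$ and $\|f\|_p$, such that
$$
|\f(x)-\f(y)|\leq C\,|\log \dist(x,y)|^{-\alpha}\qquad\text{whenever } \dist(x,y)\leq 1/2 .
$$
\end{thmA}

Here $\dist$ is any distance on $X$ which is locally comparable to the euclidean distance in local embeddings.

\begin{thmB}
Let $X$ be the product of the normal quartic surface
$$
\{x^4+y^4+z^4+xyzw=0\}\subset\PP^3
$$
with $\PP^{n-2}$, $n\geq3$, and let $\omega$ be any K\"ahler form on $X$. There is a continuous function $f\geq 0$ such that the solution of $(\omega+dd^c\f)^n=f\omega^n$ is not H\"older continuous. More precisely, there are points $x_j\neq y_j$ with $\delta_j:=\dist(x_j,y_j)\to0$ such that, for every $\tau>3$,
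$$
\f(x_j)-\f(y_j)\geq \exp\big(-(\log|\log\delta_j|)^{\tau}\big)\qquad\text{for $j$ large}.
$$
The same happens for the $\omega$-psh envelope of a suitable smooth function.
\end{thmB}

The bound in Theorem A is $C\exp(-\alpha\log|\log\delta|)$. The two statements thus determine the optimal general modulus up to the power of $\log|\log\delta|$ in the exponent. In particular no modulus $\exp(-|\log\delta|^{\gamma})$ holds in general, however small $\gamma>0$ is.

For Theorem A we replace translations, which do not exist on $X$, by the multivalued translations attached to a finite projection onto a ball. At most points one of the $d$ branches barely changes $\f$. Doubling the variables turns this fraction $1/d$ into a contraction of the modulus of continuity between the scales $r$ and $r^N$. Continuity is not assumed, so we also get a new proof of the theorem of Cho and Choi on normal spaces.

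For Theorem B we use that the quartic has a cusp singularity, whose punctured neighborhood has a flat affine structure. We construct analytic discs which come extremely close to the cusp and along which this structure is only moderately distorted. Flat tubes around their graphs are thick at the boundary and very thin at the center, and we show that they are zero sets of psh functions of controlled size.

\section{A logarithmic modulus of continuity}

We work in the following setting, which covers Theorem A as well as singular K\"ahler-Einstein potentials:
\begin{itemize}
\item $(X,\omega)$ is a connected compact normal K\"ahler space of dimension $n$;
\item $\pi:\tilde X\to X$ is a K\"ahler resolution, with a smooth volume form $dV$;
\item $\mu=\pi_*(F\,dV)$, where $0\leq F\in L^p(dV)$, $p>1$, and $\mu(X)=\int_X\omega^n$.
\end{itemize}
By \cite{EGZ09} the equation
\begin{equation}\label{eq:MA}
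(\omega+dd^c\f)^n=\mu,\qquad \inf_X\f=0,
\end{equation}
has a unique bounded $\omega$-psh solution, and $0\leq\f\leq M$. We only use the equation through the stability estimate of \cite[Section 3]{EGZ09} and \cite[Proposition 5.2]{GZ12}, in the following form: if $\f'$ is $\omega$-psh and $\f\leq\f'\leq\f+1$, then
\begin{equation}\label{eq:stab}
\sup_X(\f'-\f)\leq C\Big(\int_{\pi^{-1}\{\f'>\f\}}dV\Big)^{\gamma}.
\end{equation}
The constants $M,C,\gamma>0$ depend only on the geometric data, $p$ and $\|F\|_p$.

\begin{thm}\label{thm:log}
The solution of \eqref{eq:MA} satisfies
$|\f(x)-\f(y)|\leq C|\log\dist(x,y)|^{-\alpha}$ for $\dist(x,y)\leq 1/2$. The constants $C,\alpha>0$ depend only on the geometric data, $p$ and $\|F\|_p$.
\end{thm}

We shall use two standard facts on normal spaces \cite{Dem85}. A bounded psh function defined outside a nowhere dense analytic set $A$ extends to a psh function. The value of a psh function at any point is its upper limit along the complement of $A$.

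\subsection{A uniform Harnack inequality}

We cover $X$ by finitely many charts $\Omega\subset\C^n\times\C^{n'}$ with the following properties.
\begin{itemize}
\item The projection $q:\Omega\to\B$ onto a ball of $\C^n$ is a finite branched covering of degree $d$, unramified outside a hypersurface $D=\{g=0\}\subset\B$.
\item $\Omega$ has diameter at most $1$, and $\omega=dd^c\rho$ with $\rho$ smooth and $\rho-|z|^2$ psh.
\end{itemize}
We assume that these data extend to slightly larger charts, and that smaller open sets $\Omega'\Subset\Omega$ still cover $X$. Balls $B(y,r)$ centered in $\Omega$ are euclidean balls intersected with $\Omega$. We set $\delta(z):=\dist(q(z),D)$.

Each coordinate function on $\Omega$ is a root of a monic polynomial of degree $d$ whose coefficients are holomorphic functions of $q$. Over a ball of radius $r$ it therefore takes its values in $d$ discs of radius $Cr^{1/d}$. Hence
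\begin{equation}\label{eq:diam}
\text{connected subsets of $q^{-1}(B(b,r))$ have diameter at most $Cr^{1/d}$.}
\end{equation}
Each connected component of $q^{-1}(B(b,r))$ is a branched covering of $B(b,r)$. The $\eta$-neighborhood of $D$ has volume $O(\eta^2)$, so that
\begin{equation}\label{eq:far}
\text{a small ball of radius $r$ in $\B$ has a point at distance $\geq r^{n+1}$ from $D$.}
\end{equation}

The first lemma is a quantitative form of local irreducibility.

\begin{lem}\label{lem:path}
There is $N_0\geq1$ with the following property. Let $0<\eta\leq r$ with $r$ small, and let $z,z'$ be points near $\overline{\Omega'}$ such that $|z-z'|\leq r^{N_0}$ and $\delta(z),\delta(z')\geq\eta$. Then $z$ and $z'$ are joined by a path in $B(z,r)$ along which $\delta\geq\eta^{N_0}$.
\end{lem}

\begin{proof}
Let $\varpi:\tilde\Omega\to\Omega$ be a resolution on which $G:=g\circ q\circ\varpi$ has normal crossings. The relevant compact part of $\tilde\Omega$ is covered by finitely many coordinate charts, in each of which $G$ is a unit times a monomial of degree at most $N_1$. By the \L ojasiewicz inequality we may also assume that $C^{-1}\delta^{N_1}\leq|g\circ q|\leq C\delta$.

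Let $\tilde z,\tilde z'$ be preimages of $z,z'$. Applied on $\tilde\Omega\times\tilde\Omega$, the \L ojasiewicz inequality provides points $x,x'$ such that
\begin{equation}\label{eq:loj}
\varpi(x)=\varpi(x'),\qquad \dist(\tilde z,x)+\dist(\tilde z',x')\leq C|z-z'|^{1/N_2}.
\end{equation}
The right-hand side is at most $r^3$ if $N_0$ is large. Since $\Omega$ is normal, the fibre of $\varpi$ through $x$ and $x'$ is connected. We can thus find a finite chain of coordinate polydiscs of radius $r^2$, centered on this fibre, such that the first contains $\tilde z$, the last contains $\tilde z'$, and consecutive ones share a ball of radius $cr^2$. Their images lie in $B(z,r)$.

In such a polydisc $Q$, let $Q^*$ be the set where all the coordinates occurring in the monomial have modulus $>\eta^{4N_1}$. This set is connected, and
$$
Q\cap\{|G|\geq\eta^{3N_1}\}\subset Q^*\subset\{|G|\geq c\,\eta^{4N_1^2}\}.
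$$
We have $|G|\geq\eta^{3N_1}$ at $\tilde z$, at $\tilde z'$, and at some point of each shared ball. The union of the sets $Q^*$ is therefore connected and contains $\tilde z$ and $\tilde z'$. The lemma follows.
\end{proof}

The next statement is an analogue of Izumi's inequality \cite{Izu85} which is uniform in the point and in the scale.

\begin{prop}\label{prop:harnack}
There is $N\geq1$ such that for every $\Lambda\geq1$ the following holds, with some constant $C_\Lambda$, for all small $r$. Let $y\in\Omega'$, let $v\geq0$ be bounded and plurisuperharmonic on $B(y,r)$, and let $z_0\in B(y,r^N)$. Then there is $b\in\B\setminus D$ such that $|b-q(y)|\leq r^\Lambda$ and
$$
v(z)\leq C_\Lambda\, v(z_0)\qquad\text{for all } z\in q^{-1}(b)\cap B(y,r^N).
$$
\end{prop}

\begin{proof}
Set
$$
N=4dN_0+1,\qquad \Lambda_1=(n+1)(\max(\Lambda,4dN)+1),\qquad \eta=r^{N_0\Lambda_1}/4 .
$$
Constants may depend on $\Lambda$. When $\delta(z)\geq4\eta$, let $s_z$ be the section of $q$ over $B(q(z),4\eta)$ through $z$, and let $\bar v(z)$ be the mean of $v\circ s_z$ on $B(q(z),\eta)$. The function $\bar v$ is continuous. Since $v\circ s_z$ is nonnegative and superharmonic,
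\begin{equation}\label{eq:weak}
v\circ s_z\geq4^{-n}\,\bar v(z)\qquad\text{on } B(q(z),\eta).
\end{equation}

\smallskip
\emph{Step 1.} Let $x\in B(y,2r^N)$, let $R\in\{r^{2d},r^{2dN}\}$, and let $W$ be the component of $q^{-1}(B(q(x),R))$ containing $x$. It has degree $e\leq d$, and it lies in $B(y,r)$ by \eqref{eq:diam}.

For $b\notin D$ and $k\leq e$, let $V_k(b)$ be the sum of the $k$ smallest values of $v$ on $W\cap q^{-1}(b)$. Locally $V_k$ is a minimum of plurisuperharmonic functions. It thus extends to a nonnegative plurisuperharmonic function on $B(q(x),R)$. Let $I_k$ be its infimum on $B(q(x),3R^2)$. Note that $I_1\leq v(x)$.

Let $b\in B(q(x),2R^2)$ be at distance $\geq4\eta$ from $D$, and let $\bar v_1(b)\leq\dots\leq\bar v_e(b)$ be the values of $\bar v$ on $W\cap q^{-1}(b)$. We claim that
\begin{equation}\label{eq:bands}
I_k/d\leq\bar v_k(b)\leq CI_k .
\end{equation}
The mean of $V_k$ on $B(b,\eta)$ is at most $k\bar v_k(b)$, which gives the first inequality. For the second, observe that $t\mapsto\inf_{B(b,e^t)}V_k$ is concave, and nonnegative at $t=\log(R/2)$. Together with \eqref{eq:weak} this yields
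$$
4^{-n}\bar v_k(b)\leq\inf_{B(b,\eta)}V_k\leq\frac{\log(R/(2\eta))}{\log(1/(12R))}\inf_{B(b,6R^2)}V_k\leq CI_k .
$$

\smallskip
\emph{Step 2.} Apply \eqref{eq:bands} with $x=z_0$, $R=r^{2dN}$ and $k=1$, at a point of $B(q(z_0),R^2)$ given by \eqref{eq:far}. In view of \eqref{eq:diam}, we obtain $z_1\in B(y,2r^N)$ such that
$$
\delta(z_1)\geq r^{\Lambda_1},\qquad \bar v(z_1)\leq Cv(z_0).
$$

\smallskip
\emph{Step 3.} Choose $b_0\in B(q(y),r^\Lambda/2)$ at distance $\geq r^{\Lambda_1}$ from $D$, and set $Z=q^{-1}(b_0)\cap B(y,2r^N)$. Let now $R=r^{2d}$. By Lemma \ref{lem:path}, each $z\in Z$ is joined to $z_1$ by a path in $B(z_1,R^2)$ along which $\delta\geq4\eta$.

Apply \eqref{eq:bands} with $x=z_1$. Along this path the continuous function $\bar v$ takes its values in the union of at most $d$ intervals $[I_k/d,CI_k]$. Hence
$$
\bar v(z)\leq(dC)^d\,\bar v(z_1)\leq C'v(z_0).
$$
By the definition of $\bar v$, there is $b\in B(b_0,\eta)$ with $\sum_{z\in Z}v(s_z(b))\leq dC'v(z_0)$. By \eqref{eq:diam}, every point of $q^{-1}(b)\cap B(y,r^N)$ is of the form $s_z(b)$ with $z\in Z$.
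\end{proof}

\subsection{Proof of Theorem \ref{thm:log}}

We normalize the distance so that $\dist(z,y)\leq|z-y|/2$ in each chart, and we take the same $N$ in all charts. Set
$$
m(r):=\sup\left\{\frac{\f(z)-\f(y)}{1+\f(y)}\ ;\ \dist(z,y)\leq r\right\}\in[0,M].
$$
The denominator will allow us to localize. It plays the role of the choice of an extremal point in Ko\l odziej's proof of continuity \cite{Kol98,DZ10}.

\begin{proof}
We show that there are $\theta,\gamma'\in\,]0,1[$ such that, for $r$ small,
\begin{equation}\label{eq:contract}
m(r^{N+1})\leq\max\{(1-\theta)\,m(r),\ r^{\gamma'}\}.
\end{equation}
Iterating along $r_k=r_0^{(N+1)^k}$ gives $m(r_k)\leq C(1-\theta)^k$. This is the theorem, with $\alpha=-\log(1-\theta)/\log(N+1)$.

Assume that \eqref{eq:contract} fails. Then $\lambda:=m(r)>r^{\gamma'}$, and in some chart there are $y_0\in\Omega'$ and $z_0\in B(y_0,r^N)$ such that
\begin{equation}\label{eq:pair}
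\f(z_0)-\f(y_0)>(1-\theta)\lambda(1+\f(y_0)).
\end{equation}
Fix $\delta_0\in\,]0,1[$, independent of $y_0$, such that $B(y_0,3\delta_0)\Subset\Omega$. Set
$$
\kappa=\frac{\delta_0^2}{4d},\qquad\e=\frac\kappa N,\qquad\Lambda=d\Big(2+\frac1\e\Big).
$$
We choose $\theta$ so that $2C_\Lambda(1+M)\theta\leq\kappa$ in every chart. The exponent $\gamma'$ is chosen at the end.

\smallskip
\emph{Doubling the variables.} Let $C_1\geq1$ be such that $\rho$ is $C_1/2$-Lipschitz. Consider the psh functions $u=\f+\rho$ and $U=(1+\lambda)u+\lambda$ on $\Omega$, and the psh functions on $\Omega\times\Omega$
\begin{align*}
T(z,y)&=u(z)+\lambda\big(\rho(y)-|y-y_0|^2\big)-C_1r,\\
S(z,y)&=U(y)+\e\lambda\Big(1+\frac{\log|z-y|}{|\log r|}\Big).
\end{align*}
The definition of $\lambda$ gives
\begin{equation}\label{eq:T}
T(z,y)\leq U(y)-\lambda|y-y_0|^2\qquad\text{when }|z-y|\leq2r.
\end{equation}
In particular $T\leq S$ when $r\leq|z-y|\leq2r$. The function
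$$
\Theta:=\begin{cases}\max(T,S)&\text{if }|z-y|<2r,\\ S&\text{otherwise}\end{cases}
$$
is therefore bounded and psh. We have
\begin{equation}\label{eq:S}
\Theta\leq U(y)+\e\lambda\ \text{ everywhere},\qquad S\leq U(y)-\lambda\ \text{ when }|z-y|\leq r^{1+1/\e}.
\end{equation}

By \eqref{eq:T}, the plurisuperharmonic function $v(z):=U(y_0)-T(z,y_0)$ is nonnegative on $B(y_0,r)$. By \eqref{eq:pair},
$$
v(z_0)\leq\theta(1+M)\lambda+2C_1r\leq2\theta(1+M)\lambda .
$$
Let $b$ be given by Proposition \ref{prop:harnack}, and let $a=b-q(y_0)$. For $y\in B(y_0,2\delta_0)$ with $q(y)+a\notin D$, set
$$
\p(y):=\frac1d\sum_{q(z)=q(y)+a}\Theta(z,y).
$$
The points $z$ are locally holomorphic functions of $y$. Thus $\p$ extends to a bounded psh function on $B(y_0,2\delta_0)$. We estimate it in three ways.

\smallskip
\emph{At the center.} Let $q(z)=b$. If $|z-y_0|\geq r^N$, then $S(z,y_0)\geq U(y_0)-\e N\lambda$. Otherwise $T(z,y_0)\geq U(y_0)-C_\Lambda v(z_0)$. Our choice of $\e$ and $\theta$ gives
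\begin{equation}\label{eq:center}
\p(y_0)\geq U(y_0)-\kappa\lambda .
\end{equation}

\smallskip
\emph{Away from the center.} The component of $q^{-1}(B(q(y),2r^\Lambda))$ through $y$ contains a point $z$ above $q(y)+a$. By \eqref{eq:diam}, any such point satisfies $|z-y|\leq r^{1+1/\e}$. By \eqref{eq:T} and \eqref{eq:S}, it contributes $\Theta(z,y)\leq U(y)-\lambda|y-y_0|^2$. Therefore
\begin{equation}\label{eq:away}
\p(y)\leq U(y)+\lambda\Big(\e-\frac{\delta_0^2}d\Big)\leq U(y)-3\kappa\lambda\qquad\text{when }|y-y_0|\geq\delta_0 .
\end{equation}

\smallskip
\emph{At most points.} Cover the set of points of $q(B(y_0,2\delta_0))$ at distance $\geq4r^2$ from $D$ by balls of radius $r^2$ centered in this set, with bounded overlap. Let $B$ be one of them and let $s$ be a section of $q$ over $4B$. The function $u\circ s$ is psh and uniformly bounded, so the mean of $|\nabla(u\circ s)|$ on $2B$ is at most $Cr^{-2}$. Since $|a|\leq r^4$, the mean on $B$ of $|u\circ s(\cdot+a)-u\circ s|$ is at most $Cr^2$.

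By Chebyshev's inequality there is a set $E$, with $\Vol(q(E))\leq Cr$, such that for $y\notin E$ the point $z$ of the previous paragraph can be chosen with $u(z)\leq u(y)+r$. Then
$$
T(z,y)\leq u(y)+\lambda\rho(y)=U(y)-\lambda(1+\f(y))\leq U(y)-\lambda .
$$
With \eqref{eq:S} we get
\begin{equation}\label{eq:most}
\p(y)\leq U(y)+\lambda\Big(\e-\frac1d\Big)\leq U(y)-3\kappa\lambda\qquad\text{when }y\notin E .
\end{equation}
A small negative power of the Jacobian of $q\circ\pi$ is integrable. H\"older's inequality thus gives $\int_{\pi^{-1}(E)}dV\leq Cr^{c}$ for some geometric constant $c>0$.

\smallskip
\emph{Conclusion.} Set
$$
\f':=\f+\frac{\max(\p+2\kappa\lambda,\,U)-U}{1+\lambda}\quad\text{on }B(y_0,2\delta_0),\qquad\f':=\f\quad\text{elsewhere}.
$$
On the ball, $(1+\lambda)(\f'+\rho)=\max(\p+2\kappa\lambda,U)-\lambda$ is psh. By \eqref{eq:away}, $\f'$ is therefore $\omega$-psh on $X$. We have $\f\leq\f'\leq\f+1$ by \eqref{eq:S}, and $\{\f'>\f\}\subset E$ by \eqref{eq:most}. Now \eqref{eq:center} and \eqref{eq:stab} yield
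$$
\frac{\kappa\lambda}{1+M}\leq\f'(y_0)-\f(y_0)\leq Cr^{c\gamma}.
$$
If $\gamma'<\min(1,c\gamma)$ and $r$ is small, this contradicts $\lambda>r^{\gamma'}$.
\end{proof}

\section{Failure of H\"older continuity}

We recall the description of cusp singularities \cite[\S2]{Hir73}. The data are:
\begin{itemize}
\item a lattice $\mathcal M$ in a real quadratic field, viewed in $\R^2$ through the two real embeddings;
\item a totally positive unit $\epsilon>1$ preserving $\mathcal M$, which acts on $\C^2$ by $\epsilon\cdot(w_1,w_2)=(\epsilon w_1,\epsilon^{-1}w_2)$.
\end{itemize}
The group $\mathcal M\rtimes\epsilon^{\Z}$ acts freely on the product $\HH^2$ of two upper half-planes. We write $[w]$ for the class of $w$. With $y=\mathrm{Im}\,w$, set
$$
\sigma(w)=\sqrt{y_1y_2},\qquad\ell(w)=\log(y_1/y_2).
$$
The function $\sigma$ is invariant, and $\ell$ is invariant modulo $2\log\epsilon$. For $\sigma_*>0$, the space
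$$
Y=\{[w]\ ;\ \sigma(w)>\sigma_*\}\cup\{o\}
$$
is a normal surface, in which $[w]\to o$ if and only if $\sigma(w)\to\infty$. The germ $(Y,o)$ is called a cusp. Let $\mathcal M^*_+$ be the set of points of the dual lattice with positive coordinates, and write $\mathbf e(\cdot)=\exp(2\pi i\,\cdot)$. The holomorphic functions on $Y$ vanishing at $o$ are the absolutely convergent series
\begin{equation}\label{eq:fourier}
\sum_{\nu\in\mathcal M^*_+}c_\nu\,\mathbf e(\langle\nu,w\rangle),\qquad c_{\epsilon\nu}=c_\nu .
\end{equation}

The quartic of Theorem B has a single singular point, $x^4+y^4+z^4+xyz=0$, and this point is a cusp \cite{Kar75}. Theorem B is thus a special case of the following one, which also applies to products of Hilbert modular surfaces with curves.

\begin{thm}\label{thm:cusp}
Let $(X,\omega)$ be a connected compact normal K\"ahler space of dimension $n\geq3$. Assume that some germ of $X$ is isomorphic to the product of a cusp with $(\C^{n-2},0)$. Then the conclusions of Theorem B hold on $X$.
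\end{thm}

\subsection{Flat coordinates near a cusp}

We measure $\xi\in\C^2$ with the invariant norms
$$
|\xi|_w=\max\big(e^{-\ell(w)/2}|\xi_1|,\ e^{\ell(w)/2}|\xi_2|\big),
$$
and we write $|\xi|=\max(|\xi_1|,|\xi_2|)$. The next lemma shows that small flat displacements can be detected by globally defined holomorphic functions.

\begin{lem}\label{lem:cusp}
There are bounded holomorphic functions $P_1,P_2,P_3$ on $Y$, disjoint closed arcs $I_1,I_2,I_3$ of the circle $\R/(2\log\epsilon)\Z$, and $c,C>0$, with the following properties. Set $h_k(z,w)=P_k(z)/P_k([w])-1$. For $\sigma(w)$ large and $|\xi|_w\leq c$:
\begin{enumerate}[(i)]
\item the map $\xi\mapsto[w+\xi]$ is injective, and $\dist([w],o)\leq e^{-c\sigma(w)}$;
\item if $\ell(w)\notin I_k$, then $|P_k([w])|\geq e^{-C\sigma(w)}$ and $|h_k([w+\xi],w)|\leq C|\xi|_w$;
\item if $\ell(w)\notin I_k\cup I_l$ with $k\neq l$, then $\max_{i\in\{k,l\}}|h_i([w+\xi],w)|\geq c|\xi|_w$.
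\end{enumerate}
\end{lem}

\begin{proof}
By invariance we may assume $|\ell(w)|\leq\log\epsilon$. Suppose that $w+\xi'=\epsilon^j(w+\xi)+m$. Comparing the values of $\ell$ gives $j=0$, and then $m=0$ because $\mathcal M$ is discrete.

The products $\nu_1\nu_2$, $\nu\in\mathcal M^*_+$, are bounded away from zero, so $\langle\nu,y\rangle\geq c\,\sigma(w)$. Compare the terms of a series \eqref{eq:fourier} at $y$ and at $2\sigma_*y/\sigma(w)$. This shows that its sum is $O(e^{-c\sigma(w)})$. Applying this to the coordinates of a local embedding completes the proof of (i).

For $\nu\in\mathcal M^*_+$ consider the Poincar\'e series $P=\sum_{j\in\Z}\mathbf e(\langle\epsilon^j\nu,w\rangle)$. We have
$$
\langle\epsilon^j\nu,y\rangle=2\sqrt{\nu_1\nu_2}\;\sigma(w)\cosh\Big(\frac{\ell(w)+\log(\nu_1/\nu_2)}2+j\log\epsilon\Big).
$$
Hence $P$ is bounded on $Y$. Moreover the minimum in $j$ is attained only once, unless $\ell(w)$ is one particular point $\ell_\nu$ of the circle. Choose three vectors $\nu$ with distinct points $\ell_\nu$. Let $P_k$ be the corresponding series, and let $I_k$ be small arcs centered at these points.

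If $\ell(w)\notin I_k$, one exponent $\nu^k$ dominates:
$$
P_k([w+\xi])=\mathbf e(\langle\nu^k,w+\xi\rangle)\big(1+O(e^{-c\sigma(w)})\big)\qquad\text{for }|\xi|\leq1 .
$$
By the Cauchy estimates,
$$
h_k([w+\xi],w)=2\pi i\langle\nu^k,\xi\rangle+O\big(|\xi|^2+e^{-c\sigma(w)}|\xi|\big).
$$
The $\nu^k$ range over a finite set. For $k\neq l$ the vectors $\nu^k,\nu^l$ are not proportional, since they define different points $\ell_\nu$. This gives (ii) and (iii).
\end{proof}

\subsection{Slowly varying discs}

We need discs in $\HH^2$ of small hyperbolic speed, along which $\sigma$ is large at the center and almost constant on the boundary. We build them from Riesz products \cite[Chapter V]{Zyg}. Let $\Delta$ be the unit disc.

\begin{lem}\label{lem:riesz}
Let $t>0$ be small and let $J\leq t^{-3}$ be a positive integer. There are positive harmonic polynomials $H_+,H_-$ on $\bar\Delta$, of degree at most $5^J$, such that $H_\pm(0)=1$ and
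\begin{enumerate}[(i)]
\item $|\log H_\pm|\leq3tJ$ and $H_+H_-\leq2$ on $\bar\Delta$;
\item $(1-t^2/2)^J\leq H_+H_-\leq2(1-t^2/2)^J$ on $\partial\Delta$;
\item $|\nabla\log H_\pm(\zeta)|\leq Ct/(1-|\zeta|)$, where $C$ is an absolute constant.
\end{enumerate}
\end{lem}

\begin{proof}
Set $p_\pm(\vartheta)=1\pm t\cos\vartheta+\frac{t^2}4\cos2\vartheta$. Then
$$
p_+p_-=1-\frac{t^2}2+\frac{t^4}{16}\cos^22\vartheta\leq1 .
$$
Let $H_\pm$ be the harmonic extension of $\prod_{j=0}^{J-1}p_\pm(5^j\vartheta)$. Property (ii), the bound on the degree and the bound on $\log H_\pm$ are clear. We now drop the index $\pm$.

Fix $\zeta=(1-\delta)e^{i\vartheta_0}$ with $0<\delta\leq1$. Let $k$ be the number of indices $0\leq j<J$ with $5^j\delta<1$. Split the product as $AB$, where $A$ contains the factors with $j<k$. For $|\vartheta-\vartheta_0|\leq\pi$ put $x=|\vartheta-\vartheta_0|/\delta$. Then
$$
\Big|\log\frac{A(\vartheta)}{A(\vartheta_0)}\Big|\leq Ct\sum_{j<k}\min(1,5^j\delta x)\leq Ct\log(2+x),\qquad|A'|\leq\frac{Ct}\delta A .
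$$
It follows that
$$
|A(\vartheta)-A(\vartheta_0)|+\delta|A'(\vartheta)|\leq Ct(1+x)^{1/2}A(\vartheta_0).
$$
On the other hand
$$
B-1=\sum_{k\leq i<J}\big(p(5^i\vartheta)-1\big)\prod_{k\leq j<i}p(5^j\vartheta).
$$
The $i$-th term only has frequencies of modulus at least $5^i/2$, and the sum of the moduli of its Fourier coefficients is at most $2t(1+2t)^{i-k}$. Thus $B=1+b'$, with $b$ periodic and $|b|\leq Ct\delta$. Taking $\delta=1$ shows that $H(0)=1$.

Let $K(\vartheta)$ be the Poisson kernel at $\zeta$, or $\delta$ times its gradient in $\zeta$. In both cases $|K|+\delta|K'|\leq C\delta^{-1}(1+x)^{-2}$. Therefore
$$
\int KAB=\int KA-\int(KA)'\,b=A(\vartheta_0)\Big(\int K+O(t)\Big).
$$
We obtain $H(\zeta)=A(\vartheta_0)(1+O(t))$ and $\delta|\nabla H(\zeta)|=O(t)A(\vartheta_0)$. This proves (iii). It also completes (i), because $A_+A_-\leq1$.
\end{proof}

\subsection{A psh function vanishing on a flat tube}

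The following proposition is the heart of the construction.

\begin{prop}\label{prop:block}
Fix $\sigma_0$ large. There is $c>0$ with the following property. For $L$ large, set $\beta=e^{-4L}$ and $\Delta'=\{|\zeta|<1+\beta\}$. There are a holomorphic map $\phi:\Delta'\to\{\sigma\geq\sigma_0\}\subset Y\setminus\{o\}$ and a psh function $u$ on $\Delta'\times Y$ such that
\begin{enumerate}[(i)]
\item $\log|\log\dist(\phi(0),o)|\geq cL^{1/3}$;
\item $0\leq u\leq e^{3L}$ and $u(0,o)\geq1$;
\item $u=0$ on the $e^{-9L}$-neighborhood of the circle $\{(\zeta,\phi(\zeta))\ ;\ |\zeta|=1-\beta\}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The disc.} Let $\kappa\in\,]0,1[$ be a small constant, to be fixed independently of $L$. Apply Lemma \ref{lem:riesz} with $t=L^{-1/3}$ and $J=\lfloor\kappa L\rfloor$. Set $s=\sigma_0(1-t^2/2)^{-J/2}$, so that
\begin{equation}\label{eq:s}
\log s=\frac{\kappa}{4t}+O(1).
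\end{equation}
Let $\Phi:\bar\Delta\to\HH^2$ be a polynomial map with $\mathrm{Im}\,\Phi=(sH_+,sH_-)$. The function $\sigma\circ\Phi=s\sqrt{H_+H_-}$ is superharmonic. The lemma thus gives, on $\bar\Delta$ and for $L$ large,
\begin{equation}\label{eq:Phi}
\sigma(\Phi(0))=s,\quad\sigma_0\leq\sigma\circ\Phi\leq2s,\quad|\ell\circ\Phi|\leq L/10,\quad|\Phi'|\leq e^{2L}.
\end{equation}
The last bound follows from Bernstein's inequality and $\log5<2$. Since $\sigma\circ\Phi\leq\sqrt2\,\sigma_0$ on $\partial\Delta$, it also implies that
\begin{equation}\label{eq:shallow}
\sigma\circ\Phi\leq2\sigma_0\qquad\text{for }|\zeta|\geq1-4\beta .
\end{equation}
By \eqref{eq:Phi}, the norms $|\xi|$ and $|\xi|_{\Phi(\zeta)}$ differ by a factor of at most $e^{L/20}$. Hence $(\zeta,\xi)$ are holomorphic coordinates near the closure, in $\Delta\times Y$, of the tube
$$
\mathcal T=\{(\zeta,[\Phi(\zeta)+\xi])\ ;\ \zeta\in\Delta,\ |\xi|<e^{-L}\}.
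$$

\smallskip
\emph{The pieces.} Define
$$
a_0=\frac13\Big(4+\frac{\log|\xi|}L\Big)_+\ \text{ in }\mathcal T,\qquad a_0=1\ \text{ outside }\mathcal T .
$$
This function is continuous, and psh away from $\partial\mathcal T$. For $k=1,2,3$, define on the open set $\{\ell(\Phi(\zeta))\notin I_k\}\times Y$ the psh function
$$
a_k(\zeta,z)=\Big(3+\frac{\log|h_k(z,\Phi(\zeta))|}L\Big)_+ .
$$
By Lemma \ref{lem:cusp}(ii) we have $\log|h_k|\leq\log|\xi|+L/10$ in $\mathcal T$, and $\log|h_k|\leq Cs$ everywhere. Consequently
\begin{equation}\label{eq:ak}
a_k\leq C_2s,\qquad\text{and}\qquad a_0\geq0.3\ \text{ wherever }a_k>0 .
\end{equation}

\smallskip
\emph{The weights.} Fix smooth functions $0\leq\chi_k\leq1$ on the circle, $k=1,2,3$, with disjoint supports and such that $\chi_k=1$ near $I_k$. Set $\chi_0=0$, $\Lambda=2\log(4C_2s)$, and
$$
W_k(\zeta)=(1-|\zeta|^2)^{1/2}\exp\big(\Lambda\,\chi_k(\ell(\Phi(\zeta)))\big).
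$$
We claim that $W_k$ is superharmonic. We have $\ell\circ\Phi=\log H_+-\log H_-$, and $\partial_\zeta\partial_{\bar\zeta}\log H_\pm=-|\partial_\zeta\log H_\pm|^2$. By \eqref{eq:s}, $\Lambda t\leq\kappa$ for $L$ large. Lemma \ref{lem:riesz}(iii) therefore gives
$$
\frac{\partial_\zeta\partial_{\bar\zeta}W_k}{W_k}=\partial_\zeta\partial_{\bar\zeta}\log W_k+|\partial_\zeta\log W_k|^2\leq\frac{-\frac12+\frac14|\zeta|^2+C\kappa}{(1-|\zeta|^2)^2},
$$
where $C$ only depends on the $\chi_k$. We fix $\kappa$ so that $C\kappa\leq1/4$.

The function $(a,b)\mapsto a^2/(-b)$ is convex and nondecreasing in each variable on $\{a\geq0,\ b<0\}$. Hence $a_k^2/W_k$ is psh wherever $a_k$ is.

\smallskip
\emph{Gluing.} On $\Delta\times Y$ set
$$
u_0=\max_{0\leq k\leq3}\ a_k^2/W_k ,
$$
where undefined terms are omitted. We check that $u_0$ is psh.

Where $\chi_k(\ell\circ\Phi)=1$ and $a_k>0$, \eqref{eq:ak} gives $e^{-\Lambda}a_k^2\leq1/16<a_0^2$. The $k$-th term is thus dominated by the term $k=0$ near the boundary of its domain of definition.

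For each $\zeta$, at least two of the numbers $\chi_k(\ell(\Phi(\zeta)))$, $k=1,2,3$, vanish. Near $\partial\mathcal T$, Lemma \ref{lem:cusp}(iii) shows that one of the corresponding indices satisfies $\log|h_k|\geq\log|\xi|-L/10$, so that $a_k\geq1.8$. As $a_0\leq1$, the term $k=0$ may be replaced there by $1/W_0$ without changing $u_0$. Hence $u_0$ is locally a maximum of psh functions.

\smallskip
\emph{Conclusion.} Set $\phi(\zeta)=[\Phi((1-2\beta)\zeta)]$ and $u(\zeta,z)=u_0((1-2\beta)\zeta,z)$. Property (i) follows from Lemma \ref{lem:cusp}(i) and \eqref{eq:s}. We have $u\leq(C_2s)^2\beta^{-1/2}\leq e^{3L}$, and $u(0,o)\geq1$ because $(0,o)\notin\mathcal T$.

Finally $u_0$ vanishes where $|\xi|\leq e^{-4L}$. By \eqref{eq:shallow}, the circle in (iii) lies over a fixed compact subset of $Y\setminus\{o\}$, on which small distances are comparable to $|\xi|_w$. In view of \eqref{eq:Phi}, the points at distance at most $e^{-9L}$ from this circle satisfy $|\xi|\leq e^{-6L}$. This proves (iii).
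\end{proof}

\subsection{Proof of Theorem \ref{thm:cusp}}

\begin{proof}
We identify a neighborhood of a point $x_0\in X$ with an open subset of $Y\times\C^{n-2}$, so that $x_0=(o,0)$. Let $\zeta$ be the first coordinate of $\C^{n-2}$. Functions of $(\zeta,z)\in\C\times Y$ are viewed as independent of the remaining coordinates. Points of $\C\times Y$ are viewed as points of $X$ whose remaining coordinates vanish.

\smallskip
\emph{Step 1: flattening $\omega$.} Near $x_0$ write $\omega=dd^c\rho$, with $\rho(x_0)=0$ and $\rho\geq c\dist(\cdot,x_0)^2$. Fix $t_0>0$ such that $\{\rho\leq3t_0\}$ is compact in the chart. Let $\chi$ be smooth, convex and nondecreasing, constant for $t\leq t_0/3$ and equal to $t$ for $t\geq t_0$. Extend $h_0=\chi(\rho)-\rho$ by zero. The form $\omega_0=\omega+dd^ch_0$ is semipositive. It vanishes on $\Omega_0=\{\rho<t_0/3\}$ and equals $\omega$ outside $\{\rho<t_0\}$.

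Let $0\leq v\leq1$ be psh in the chart. Choose a smooth nondecreasing function $\chi^*$, equal to $t/t_0-1$ for $t\leq5t_0/2$ and to $2$ for $t\geq3t_0$. Extend $\tilde v=\max(v,\chi^*(\rho))$ by the constant $2$. Then $\tilde v=v$ on $\Omega_0$. The function $\tilde v$ is psh on $\{\rho<5t_0/2\}$, and equals the fixed smooth function $\chi^*(\rho)$ on $\{\rho>2t_0\}$. Thus $c_0\tilde v$ is $\omega_0$-psh, for some $c_0\in\,]0,1/4]$ independent of $v$.

\smallskip
\emph{Step 2: infinitely many tubes.} Let $\Delta_j\subset\C$ be the disc of center $4^{-j}$ and radius $4^{-j}/8$, with normalized coordinate $\zeta_j\in\Delta$. Apply Proposition \ref{prop:block} in the variable $\zeta_j$, with a parameter $L_j\geq e^j$ chosen below. We get $\beta_j$, $\phi_j$ and $u_j$.

Let $\mathcal D_j$ be the graph of $\phi_j$ over $\{|\zeta_j|\leq1-\beta_j\}$, and let $y_j$ be its center. Let $x_j$ be the point $\zeta_j=0$, $z=o$. We take $\sigma_0$ and $j_0$ so large that these discs and points, for $j\geq j_0$, lie in a compact subset of $\Omega_0$. Let $\Gamma$ be the closure of $\bigcup_{j\geq j_0}\partial\mathcal D_j$.

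Let $K_j$ be the union of $\bar\Delta_j$, of the disc $\{|\zeta|\leq4^{-j}/2\}$, and of the discs $\{|\zeta_i|\leq2\}$ for $j_0\leq i<j$. These finitely many closed discs are disjoint. Let $G_j$ be a positive multiple of the Green function of $\C\setminus K_j$ with pole at infinity, such that $G_j\leq1$ in the chart. It is subharmonic on $\C$ and vanishes on $K_j$. By Hopf's lemma, $G_j\geq c_j(|\zeta_j|-1)$ for $1\leq|\zeta_j|\leq2$.

Choose $L_j$ so large that $e^{8L_j}G_j>e^{3L_j}$ for $1+\beta_j/2\leq|\zeta_j|\leq2$. Then
$$
v_j=\begin{cases}e^{-9L_j}\max(u_j,\,e^{8L_j}G_j)&\text{if }|\zeta_j|<1+\beta_j,\\ e^{-L_j}G_j&\text{otherwise}\end{cases}
$$
is psh in the chart, with $0\leq v_j\leq1$ and $v_j(x_j)\geq e^{-9L_j}$. For $L_j$ large, $\tilde v_j$ vanishes on the $e^{-10L_j}$-neighborhood of the whole set $\Gamma$.

Let $0\leq\eta_j\leq1$ be a smooth function which vanishes near $\Gamma$ and equals $1$ outside this neighborhood. We can arrange that its ambient $C^k$ norm is at most $C_ke^{10kL_j}$ for every $k$. Set
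$$
h=\sum_{j\geq j_0}e^{-jL_j}\eta_j,\qquad w_j=c_0\,e^{-jL_j}\tilde v_j .
$$
The function $h\geq0$ is smooth. It vanishes exactly on $\Gamma$, and to infinite order there. Each $w_j$ is $\omega_0$-psh and satisfies $0\leq w_j\leq h/2$.

\smallskip
\emph{Step 3: the lower bound.} Let $\p$ be any $\omega_0$-psh function such that
\begin{equation}\label{eq:sandwich}
w_j\leq\p\leq h\qquad\text{for all }j\geq j_0 .
\end{equation}
It is psh on $\Omega_0$ and nonpositive on $\partial\mathcal D_j$. The maximum principle gives $\p(y_j)\leq0$, whereas $\p(x_j)\geq c_0e^{-(j+9)L_j}$. The distance $\delta_j=\dist(x_j,y_j)$ satisfies $\log|\log\delta_j|\geq cL_j^{1/3}$. Since $j\leq\log L_j$, the $\omega$-psh function $\f=h_0+\p$ satisfies
$$
\f(x_j)-\f(y_j)\geq c_0e^{-(j+9)L_j}-C\delta_j\geq\exp\big(-(\log|\log\delta_j|)^\tau\big)
$$
for every $\tau>3$ and $j$ large.

The largest $\omega_0$-psh minorant $\p_0$ of $h$ satisfies \eqref{eq:sandwich}. As $h_0+\p_0$ is the $\omega$-psh envelope of the smooth function $h_0+h$, this proves the assertion on envelopes.

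\smallskip
\emph{Step 4: a continuous density.} We apply pluripotential theory on a resolution, where $\omega_0$ is semipositive and big. By \cite{Ber19},
$$
(\omega_0+dd^c\p_0)^n\leq\mathbf 1_{\{\p_0=h\}}(\omega_0+dd^ch)^n\leq g\,\omega^n,\qquad g:=C\dist(\cdot,\Gamma).
$$
The second inequality holds because $\omega_0+dd^ch$ is smooth and vanishes on $\Gamma$. This is already an example with bounded density. To make the density continuous, set
$$
G(x,s)=2g(x)\min\Big\{1,\Big(\frac{2s}{h(x)}-1\Big)_+\Big\}\quad\text{for }x\notin\Gamma,\qquad G(x,s)=0\quad\text{for }x\in\Gamma .
$$
This function is continuous, bounded, and nondecreasing in $s$. It vanishes for $s\leq h/2$ and equals $2g$ for $s\geq h$. We claim that
\begin{equation}\label{eq:G}
(\omega_0+dd^c\p)^n=G(\cdot,\p)\,\omega^n
\end{equation}
has a bounded $\omega_0$-psh solution.

Let $\mathcal C$ be the set of $\omega_0$-psh functions with supremum $0$, which is convex and compact in $L^1$. Note that $V:=\int\omega^n\leq\int g\,\omega^n$. For $w\in\mathcal C$ there is thus $s\geq0$ such that $f_w:=G(\cdot,w+s)$ has integral $V$. The number $s$ is bounded uniformly on $\mathcal C$, and by monotonicity $f_w\in L^1$ does not depend on its choice. It follows that $w\mapsto f_w$ is continuous in $L^1$. Send $w$ to the element of $\mathcal C$ whose Monge-Amp\`ere measure is $f_w\omega^n$. This map is continuous by stability \cite{EGZ09,GZ12}. Schauder's theorem gives a fixed point $w$, and $\p=w+s$ solves \eqref{eq:G}.

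We now use the comparison and domination principles \cite[Section 2]{BEGZ10}. The measure \eqref{eq:G} vanishes on $\{\p<w_j\}$, so $\p\geq w_j$. The Monge-Amp\`ere measure of $\p_0$ is carried by $\{\p_0=h\}$, so
\begin{align*}
2\int_{\{h<\p\}}g\,\omega^n&\leq\int_{\{\p_0<\p\}}(\omega_0+dd^c\p)^n\\
&\leq\int_{\{\p_0<\p\}}(\omega_0+dd^c\p_0)^n\leq\int_{\{h<\p\}}g\,\omega^n .
\end{align*}
All these integrals therefore vanish, and $\p\leq\p_0\leq h$. Thus $\p$ satisfies \eqref{eq:sandwich}. By Theorem \ref{thm:log}, $\f=h_0+\p$ is continuous. Its density $f=G(\cdot,\p)$ is then continuous as well.
\end{proof}

\section{Further remarks}

\subsection{Viscosity solutions at the boundary of the ample locus}

Let $\pi:\tilde X\to X$ be as in Section 1. The form $\theta=\pi^*\omega$ is semipositive and big. For a continuous volume form $\mu\geq0$ of positive mass, \cite{EGZ11,EGZ17} construct a bounded solution of
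$$
(\theta+dd^c\f)^n=e^{\f}\mu
$$
which is continuous on the ample locus. This solution descends to $X$, and $e^\f\mu$ has bounded density. By Theorem \ref{thm:log} it has a logarithmic modulus of continuity on all of $\tilde X$.

By \eqref{eq:loj}, a function on $X$ is H\"older continuous as soon as its pull-back is. Take $\f$ and $f$ from Theorem B, and set $\mu=\pi^*(e^{-\f}f\omega^n)$. We obtain viscosity solutions which are not H\"older continuous, on a smooth projective threefold and in the class of a big and semi-ample line bundle. The H\"older regularity of \cite{DDGHKZ} thus does not extend across the boundary of the ample locus, even for such classes.

\subsection{Approximation by envelopes}

The approximants used in \cite{EGZ15} are envelopes of smooth functions. On a compact normal K\"ahler space they have bounded Monge-Amp\`ere density by \cite{Ber19}. They therefore have a logarithmic modulus of continuity by Theorem A, and they need not be H\"older continuous by Theorem B.

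\subsection{Scope of the examples}

The singularities in Theorem \ref{thm:cusp} are log canonical, but neither log terminal nor isolated, and the density has zeros. The theorem says nothing about K\"ahler-Einstein potentials on log terminal spaces, about isolated singularities, or about surfaces. We do not know the optimal power of $\log|\log\delta|$ in the general modulus; Theorems A and B place it between $1$ and $3$.

\end{document}
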